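\documentclass[10pt,twoside,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\by}{{\boldsymbol y}}
\newcommand{\bX}{{\boldsymbol X}}
\newcommand{\bY}{{\boldsymbol Y}}
\newcommand{\bZ}{{\boldsymbol Z}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Cmax}{C_{\max}}
\newcommand{\Cavg}{C_{\mathrm{avg}}}
\newcommand{\Ccoop}{C_{\mathrm{coop}}}

\begin{document}

\title{On the Zero-Error Capacity of the\\ Binary Adder Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest rates at which two users can communicate without error over the binary adder channel. The upper bound on the sum of the two rates has long stood at $3/2$, the capacity under the average error criterion, and it has been an open question whether zero-error codes can approach this value. We show that they cannot. The proof applies a converse theorem to a pair of codewords drawn from a joint distribution under which atypical pairs become typical. This distribution is constructed by reading one code from left to right and the other from right to left.

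It is shown that every uniquely decodable pair of binary codes $A,B$ of length $n$ satisfies $|A||B|\le 2^{1.4603n}$. If one of the rates tends to $1$, the other is at most $0.394$, which improves the earlier bound $0.4228$. More generally, a multiple-access channel with two binary inputs loses sum capacity under the maximal error criterion whenever its ordinary sum capacity exceeds one bit and can be increased by cooperation.
\end{abstract}

\section{Introduction}

\IEEEPARstart{S}{uppose} that two senders share a line. In each time slot each of them transmits a bit, and the receiver observes the integer sum of the two bits. This is the \emph{binary adder channel}. When the bits agree, the receiver learns both. When they differ, it cannot tell who sent which. The senders remove the ambiguity by using codes $A$ and $B$ such that all sums of a word of $A$ and a word of $B$ are different. Such a pair of codes is called \emph{uniquely decodable}, and the problem is to find how large it can be.

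If decoding may fail for a small fraction of the pairs of messages, the answer follows from the theorem of Ahlswede \cite{ahl} and Liao \cite{liao}: the attainable rates are described by $R_1,R_2\le1$ and $R_1+R_2\le 3/2$. Much finer results are available for this average error criterion; see \cite{kosut} and its references. The zero-error problem goes back to Lindstr\"om \cite{lind} and Kasami and Lin \cite{kl}, and far less is known about it. Constructions reach a sum rate of about $1.318$ \cite{mo}. For $R_1\to1$ they give $R_2=1/4$ \cite{klwy} and slightly more \cite{wiman}.

In the other direction, Weldon \cite{weldon} bounded the rates when one of the codes is systematic, and van Tilborg \cite{vt} bounded the number of pairs of codewords at a given distance. For unrestricted codes, asymptotic improvements have been confined to the corners of the capacity region. For $R_1\to1$, Urbanke and Li \cite{ul} showed that $R_2$ stays below $1/2$. Ordentlich and Shayevitz \cite{os} obtained $R_2\le0.4798$, and Austrin, Kaski, Koivisto and Nederlof \cite{akkn} obtained $R_2\le0.4228$. To our knowledge, the bound $R_1+R_2\le3/2$ has not been improved.

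In this paper we prove that
\[
R_1+R_2\le1.4603
\]
for every uniquely decodable pair, and that $R_2\le0.394$ in the limit $R_1\to1$. We also consider noisy channels. Dueck \cite{dueck} showed by an example that the maximal and average error criteria can lead to different capacity regions. We give a simple condition on a channel with binary inputs under which the two sum capacities differ.

Our starting point is the idea of typical coalitions, which Anthapadmanabhan, Barg and Dumer \cite{abd} introduced for fingerprinting. Two random fingerprints agree in about half of the positions. By letting the decoder disregard all other pairs, these authors raised the attainable rate against two pirates from $0.2075$ to $1/4$. They derived upper bounds by viewing a random coalition as the input of a multiple-access channel. The adder channel is closely related to this setting, since its output lists exactly the positions where two words agree, together with the common symbols.

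A uniquely decodable pair cannot disregard atypical pairs of words, and we use them to prove a converse. Words that agree in $(1/2-\delta)n$ positions can produce only about
\begin{equation}\label{eq:count}
2^{n(h(1/2+\delta)+1/2-\delta)}
\end{equation}
different sums, where $h$ is the binary entropy function; this is the count of \cite{vt}. The exponent falls below $3/2$ linearly in $\delta$. For random codes, the exponent of the number of such pairs falls only quadratically. If the same were true of all codes of sum rate near $3/2$, none of them would be uniquely decodable.

The difficulty is to find that many atypical pairs in arbitrary codes. One may generate the two codewords symbol by symbol, as in Marton's coupling \cite{marton}, and encourage them to disagree at each step. However, a disagreement created in one position can force an agreement in a later one. For instance, $A=\{00,11\}$ and $B=\{01,10\}$ have no atypical pairs at all. We avoid this by generating the two words in \emph{opposite} orders. The effects of different positions then separate exactly. Time reversal was used for a similar purpose, with Brownian motions, by Courtade, Fathi and Mikulincer \cite{cfm} in a proof of a Gaussian transportation inequality.

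Section \ref{sec:def} contains the definitions, and Section \ref{sec:coupling} constructs the joint distribution of the codewords. In Section \ref{sec:sum} we prove a converse for general channels and specialize it, first to binary inputs and then to the adder channel. Section \ref{sec:corner} treats the case $R_1\to1$. Two calculus lemmas are proved in the Appendix.

\section{Problem statement}\label{sec:def}

\subsection{Notation}

Logarithms are to the base $2$, and $[n]=\{1,\dots,n\}$. Vectors of length $n$ are set in boldface. The restriction of $\bx$ to a set $J\subseteq[n]$ is written $x_J$, and $x_{<j}$ and $x_{>j}$ are the parts of $\bx$ before and after position $j$. The same conventions apply to random vectors. From now on the binary alphabet is $\{-1,1\}$. This affine change of the symbols does not affect which sums coincide.

\subsection{Uniquely decodable pairs}

\begin{definition}
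A pair of nonempty sets $A,B\subseteq\{-1,1\}^n$ is \emph{uniquely decodable} if the $|A||B|$ integer vectors $\bx+\by$, $\bx\in A$, $\by\in B$, are distinct. Its \emph{rates} are $R_1=n^{-1}\log|A|$ and $R_2=n^{-1}\log|B|$.
\end{definition}

\begin{proposition}\label{prop:minus}
If $(A,B)$ is uniquely decodable, then so is $(A,-B)$.
\end{proposition}

Indeed, $\bx-\by=\bx'-\by'$ is equivalent to $\bx+\by'=\bx'+\by$.

\subsection{Capacities}

\begin{definition}
The \emph{zero-error sum capacity} $C_0$ is the supremum of $R_1+R_2$ over all uniquely decodable pairs. The \emph{corner capacity} $C_0^*$ is the supremum of $\limsup R_2$ over sequences of uniquely decodable pairs with $n\to\infty$ and $R_1\to1$.
\end{definition}

More generally, let $W(z|x,y)$ be a discrete memoryless multiple-access channel with input alphabets $\mathcal X,\mathcal Y$. A code consists of sets $A\subseteq\mathcal X^n$, $B\subseteq\mathcal Y^n$ and a decoder. It has \emph{maximal error} at most $\varepsilon$ if every pair in $A\times B$ is recovered with probability at least $1-\varepsilon$. Let $\Cmax$ be the supremum of the sum rates attainable as $n\to\infty$ with maximal error tending to $0$. Further, let
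\[
\Cavg=\max_{P_X\times P_Y}I(X,Y;Z),\quad
\Ccoop=\max_{P_{XY}}I(X,Y;Z).
\]
These are the sum capacity for average error \cite{ahl,liao} and the capacity with cooperating senders. Thus $\Cmax\le\Cavg\le\Ccoop$.

Cartesian powers of a uniquely decodable pair are uniquely decodable, and the adder channel is deterministic. For this channel, therefore, $\Cmax=C_0$, while $\Cavg=3/2$ and $\Ccoop=\log3$.

\section{Making atypical pairs typical}\label{sec:coupling}

Let $P_A$ and $P_B$ be the uniform distributions on $A\subseteq\mathcal X^n$ and $B\subseteq\mathcal Y^n$. We use the same symbols for their marginals. Factor the first from left to right and the second from right to left:
\[
P_A(\bx)=\prod_{j=1}^n p_j(x_j|x_{<j}),\quad
P_B(\by)=\prod_{j=1}^n q_j(y_j|y_{>j}).
\]
Conditional distributions given events of probability zero are fixed arbitrarily.

For every $j$, $x_{<j}$ and $y_{>j}$, choose a distribution $\pi_j(\cdot,\cdot|x_{<j},y_{>j})$ on $\mathcal X\times\mathcal Y$ whose marginals are $p_j(\cdot|x_{<j})$ and $q_j(\cdot|y_{>j})$. We call these distributions \emph{local couplings}. Put
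\begin{equation}\label{eq:P}
P(\bx,\by)=\prod_{j=1}^n\pi_j(x_j,y_j|x_{<j},y_{>j}).
\end{equation}
Each factor is conditioned on symbols on both sides of it, so it is not immediate that $P$ sums to one. It does so for the same reason that two parties may use non-signaling boxes \cite{barrett} in different orders.

\begin{lemma}\label{lem:coupling}
For any choice of local couplings, the following hold.
\begin{itemize}
\item[(a)] $P$ is a probability distribution with marginals $P_A$ and $P_B$. In particular, it is supported on $A\times B$.
\item[(b)] Let $(\bX,\bY)$ have distribution $P$. For every $j$, the vectors $X_{<j}$ and $Y_{>j}$ are independent, and given these vectors $(X_j,Y_j)$ has distribution $\pi_j(\cdot,\cdot|X_{<j},Y_{>j})$.
\item[(c)] With $I_j=I(X_j;Y_j|X_{<j},Y_{>j})$, we have
\[
I(\bX;\bY)=\sum_{j=1}^n I_j .
\]
\end{itemize}
\end{lemma}

\begin{IEEEproof}
The variable $x_n$ occurs only in the last factor of (\ref{eq:P}). Summing over it replaces this factor by $q_n(y_n)$, which does not involve $\bx$. Now $x_{n-1}$ occurs only in factor $n-1$, and we can continue. For every $0\le j\le n$ we obtain
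\begin{equation}\label{eq:partial}
\sum_{x_{>j}}P(\bx,\by)=P_B(y_{>j})\prod_{l=1}^{j}\pi_l(x_l,y_l|x_{<l},y_{>l}).
\end{equation}
The case $j=0$ shows that $P$ is a distribution with second marginal $P_B$. The first marginal is found in the same way, by summing over $y_1,y_2,\dots,y_n$ in this order. This proves (a).

On the right side of (\ref{eq:partial}), sum over $y_1,\dots,y_{j-1}$ in this order. When its turn comes, $y_l$ occurs only in factor $l$, which is replaced by $p_l(x_l|x_{<l})$. Hence the joint distribution of $X_{<j},X_j,Y_j,Y_{>j}$ is
\[
P_A(x_{<j})\,P_B(y_{>j})\,\pi_j(x_j,y_j|x_{<j},y_{>j}),
\]
which is (b). Finally, by (a),
\[
I(\bX;\bY)=\sum_{j=1}^n\E\log
\frac{\pi_j(X_j,Y_j|X_{<j},Y_{>j})}{p_j(X_j|X_{<j})\,q_j(Y_j|Y_{>j})},
\]
and by (b) the $j$th term equals $I_j$.
\end{IEEEproof}

\section{Upper bounds on the sum capacity}\label{sec:sum}

\subsection{The general case}

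A code with small maximal error can be decoded under any distribution on $A\times B$. We use the distribution (\ref{eq:P}).

\begin{theorem}\label{thm:general}
Let $(A,B)$ be a code for $W$ with maximal error at most $\varepsilon$. Choose any local couplings, let $(\bX,\bY)$ have distribution (\ref{eq:P}), and let $\bZ$ be the channel output. Then
\begin{equation}\label{eq:general}
(1-\varepsilon)\log(|A||B|)\le1+\sum_{j=1}^n\big(I(X_j,Y_j;Z_j)+I_j\big).
\end{equation}
If $W$ is the adder channel and $(A,B)$ is uniquely decodable, then
\begin{equation}\label{eq:exact}
\log(|A||B|)=H(\bZ)+\sum_{j=1}^nI_j .
\end{equation}
\end{theorem}

\begin{IEEEproof}
By parts (a) and (c) of Lemma \ref{lem:coupling},
\[
\log(|A||B|)=H(\bX)+H(\bY)=H(\bX,\bY)+\sum_{j=1}^nI_j .
\]
For a uniquely decodable pair $H(\bX,\bY)=H(\bZ)$, which gives (\ref{eq:exact}). In general, the decoder recovers $(\bX,\bY)$ with probability at least $1-\varepsilon$, so Fano's inequality gives
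\[
H(\bX,\bY)\le I(\bX,\bY;\bZ)+1+\varepsilon\log(|A||B|).
\]
Since the channel is memoryless, the first term on the right is at most $\sum_jI(X_j,Y_j;Z_j)$.
\end{IEEEproof}

\subsection{The binary case}

Let $\mathcal X=\mathcal Y=\{-1,1\}$. Define
\begin{gather*}
U_j=\E[X_j|X_{<j}],\qquad V_j=\E[Y_j|Y_{>j}],\\
S_j=(1-U_j^2)(1-V_j^2),\qquad \bar s_J=\frac1{|J|}\sum_{j\in J}\E S_j,
\end{gather*}
and write $\bar s=\bar s_{[n]}$. By Lemma \ref{lem:coupling}(b), $U_j$ and $V_j$ are independent. Their joint distribution is therefore determined by $A$ and $B$, \emph{whatever the local couplings}. Replacing $B$ by $-B$ changes it to the distribution of $(U_j,-V_j)$ and leaves $\bar s_J$ unchanged.

The quantity $S_j$ measures how far both symbols in position $j$ are still undetermined. To relate it to the rates, let
\[
\eta(s)=h\Big(\frac{1-\sqrt{1-s}}2\Big),\qquad 0\le s\le1.
\]
Thus a symbol with mean $u$ has entropy $\eta(1-u^2)$, and $\eta(4p(1-p))=h(p)$.

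\begin{lemma}\label{lem:eta}
The function $\eta$ is increasing and concave. For $r,s\in[0,1]$ it satisfies $1-\eta(s)\ge(1-s)/(2\ln2)$ and
\begin{equation}\label{eq:eta}
\eta(r)+\eta(s)\le1+\eta(rs).
\end{equation}
\end{lemma}

The proof is in the Appendix. By the chain rule,
\begin{equation}\label{eq:chain}
\begin{aligned}
\log|A|&=\textstyle\sum_j\E\,\eta(1-U_j^2),\\
\log|B|&=\textstyle\sum_j\E\,\eta(1-V_j^2).
\end{aligned}
\end{equation}
Adding these and using (\ref{eq:eta}) and Jensen's inequality, we find that any two binary codes satisfy
\begin{equation}\label{eq:overlap}
R_1+R_2\le1+\eta(\bar s).
\end{equation}

The distributions on $\{-1,1\}^2$ with means $u$ and $v$ have the form
\begin{equation}\label{eq:pi}
\pi(x,y)=\tfrac14\big((1+ux)(1+vy)-cxy\big),
\end{equation}
where $-c$ is the covariance of the two symbols. We call $c$ \emph{admissible} if the four values are nonnegative, and we denote the mutual information of (\ref{eq:pi}) by $i(u,v,c)$.

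\begin{theorem}\label{thm:binary}
Let $W$ have binary inputs, and suppose that $1<\Cavg<\Ccoop$. Then $\Cmax<\Cavg$.
\end{theorem}

\begin{IEEEproof}
Let $G(\mu,\nu)$ be the value of $I(X,Y;Z)$ for independent inputs with means $\mu,\nu$. On the boundary of the square $[-1,1]^2$ we have $G\le1$. Hence the set $\Omega$ of maximizers of $G$ is a compact subset of the open square.

For $(\mu,\nu)$ in the open square, let $Q_{\mu\nu}$ be the output distribution. The divergence $d(x,y)=D(W(\cdot|x,y)\|Q_{\mu\nu})$ is finite and can be written as
\[
d_0+d_1(x-\mu)+d_2(y-\nu)+\gamma(x-\mu)(y-\nu),
\]
with coefficients that are continuous in $(\mu,\nu)$. Here $d_0=G$, $d_1=\partial G/\partial\mu$ and $d_2=\partial G/\partial\nu$. Recall that
\begin{equation}\label{eq:div}
I(X,Y;Z)\le\E\,d(X,Y)
\end{equation}
for every joint distribution of the inputs. On $\Omega$ we have $d_1=d_2=0$. If $\gamma$ also vanished at a point of $\Omega$, then (\ref{eq:div}) would give $\Ccoop\le\Cavg$. Consequently there are a neighborhood $N$ of $\Omega$ in the open square and constants $\gamma_0,\zeta\in(0,1)$ such that $|\gamma|\ge\gamma_0$ on $N$ and $G\le\Cavg-\zeta$ outside $N$.

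Consider a code with maximal error at most $\varepsilon$, and let $\mu_j=\E X_j$, $\nu_j=\E Y_j$. If $(\mu_j,\nu_j)\notin N$, take $c=0$ in position $j$. Then $I_j=0$, and $X_j,Y_j$ are independent by Lemma \ref{lem:coupling}(b). The $j$th term of (\ref{eq:general}) is thus at most $\Cavg-\zeta$.

If $(\mu_j,\nu_j)\in N$, let $\sigma$ be the sign of $\gamma$ at this point, and take $c=\sigma\rho S_j$ with $\rho=\gamma_0/4$. The local coupling is then the product of its marginals multiplied by
\[
1-\sigma\rho(x-U_j)(y-V_j),
\]
which is nonnegative. Bounding mutual information by the $\chi^2$ divergence gives $I_j\le\rho^2\E S_j/\ln2\le2\rho^2\E S_j$. Since $U_j$ and $V_j$ are independent, the covariance of $X_j$ and $Y_j$ is $-\sigma\rho\,\E S_j$. By (\ref{eq:div}), the $j$th term of (\ref{eq:general}) is at most
\[
\Cavg-(\rho\gamma_0-2\rho^2)\E S_j=\Cavg-\tfrac18\gamma_0^2\,\E S_j .
\]

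With $\kappa=\min(\zeta,\gamma_0^2/8)$, the two cases give
\[
(1-\varepsilon)(R_1+R_2)\le\Cavg-\kappa\bar s+1/n .
\]
If $n\to\infty$, $\varepsilon\to0$ and $R_1+R_2\to\Cavg$, this forces $\bar s\to0$. As $\Cavg>1$, we obtain a contradiction with (\ref{eq:overlap}).
\end{IEEEproof}

\subsection{The adder channel}

Theorem \ref{thm:binary} already shows that $C_0<3/2$. To obtain a numerical bound we optimize the local couplings. For $\lambda>0$ let
\begin{gather}
F_\lambda(u,v)=\max_{c\text{ admissible}}\{\lambda c-i(u,v,c)\},\label{eq:F}\\
f_\lambda(s)=F_\lambda(0,\sqrt{1-s}).\nonumber
\end{gather}
Putting $u=0$, $v=1-2p$ and $c=2\delta$ in (\ref{eq:pi}), we see that for $0\le p\le1/2$,
\begin{multline}\label{eq:f}
f_\lambda(4p(1-p))\\
=\max_{|\delta|\le p}\Big\{2\lambda\delta-h(p)+\frac{h(p+\delta)+h(p-\delta)}2\Big\}.
\end{multline}
The next lemma, also proved in the Appendix, reduces the two variables $u,v$ to one.

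\begin{lemma}\label{lem:f}
The function $f_\lambda$ is increasing and convex on $[0,1]$, and for all $u,v\in[-1,1]$,
\[
F_\lambda(u,v)+F_\lambda(u,-v)\ge2f_\lambda\big((1-u^2)(1-v^2)\big).
\]
\end{lemma}

We say that position $j$ is \emph{$\lambda$-coupled} if its local coupling attains the maximum in (\ref{eq:F}) for $(u,v)=(U_j,V_j)$. Let $\Gamma_\lambda=2^\lambda+2^{1-\lambda}$.

\begin{lemma}\label{lem:block}
Let $J\subseteq[n]$ be nonempty. Carry out the construction (\ref{eq:P}) for each of the pairs $(A,B)$ and $(A,-B)$, with all positions in $J$ being $\lambda$-coupled, and let $\bZ=\bX+\bY$. Then the mean of the two values of $\sum_{j\in J}(H(Z_j)+I_j)$ is at most
\[
|J|\big(\log\Gamma_\lambda-f_\lambda(\bar s_J)\big).
\]
\end{lemma}

\begin{IEEEproof}
Define a distribution on $\{-2,0,2\}$ by $Q(0)=2^\lambda/\Gamma_\lambda$ and $Q(\pm2)=2^{-\lambda}/\Gamma_\lambda$. Then
\[
H(Z_j)\le-\E\log Q(Z_j)=\log\Gamma_\lambda+\lambda\E[X_jY_j].
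\]
Under (\ref{eq:pi}) the mean of $xy$ is $uv-c$. For the pair $(A,B)$ and $j\in J$, Lemma \ref{lem:coupling}(b) therefore gives
\[
H(Z_j)+I_j\le\log\Gamma_\lambda+\lambda\E[U_jV_j]-\E F_\lambda(U_j,V_j).
\]
For $(A,-B)$ the same inequality holds with $-V_j$ in place of $V_j$. The middle terms cancel in the mean, which by Lemma \ref{lem:f} is at most $\log\Gamma_\lambda-\E f_\lambda(S_j)$. It remains to sum over $J$ and use the convexity of $f_\lambda$.
\end{IEEEproof}

\begin{theorem}\label{thm:sum}
Let $0\le\delta\le p<1/2$, and put
\begin{multline*}
\Psi(p,\delta)=h(\tfrac12+\delta)+\tfrac12-\delta\\
+h(p)-\frac{h(p+\delta)+h(p-\delta)}2 .
\end{multline*}
Every uniquely decodable pair, of any length, satisfies
\begin{equation}\label{eq:main}
R_1+R_2\le\max\{1+h(p),\,\Psi(p,\delta)\}.
\end{equation}
In particular,
\[
C_0\le1.4603 .
\]
\end{theorem}

\begin{IEEEproof}
Let $s_0=4p(1-p)$. If $\bar s\le s_0$, then (\ref{eq:overlap}) gives $R_1+R_2\le1+h(p)$.

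Suppose that $\bar s>s_0$. By Proposition \ref{prop:minus}, identity (\ref{eq:exact}) applies to both $(A,B)$ and $(A,-B)$. Since $H(\bZ)\le\sum_jH(Z_j)$, Lemma \ref{lem:block} with $J=[n]$ yields
\[
R_1+R_2\le\log\Gamma_\lambda-f_\lambda(\bar s)\le\log\Gamma_\lambda-f_\lambda(s_0).
\]
Choose $\lambda>0$ so that $2^\lambda/\Gamma_\lambda=1/2+\delta$. Computing the entropy of the distribution $Q$ above in two ways gives
\[
\log\Gamma_\lambda-2\lambda\delta=h(\tfrac12+\delta)+\tfrac12-\delta .
\]
Together with (\ref{eq:f}), this shows that $R_1+R_2\le\Psi(p,\delta)$.

Finally, take $p=0.097$ and $\delta=0.07$. To five decimal places,
\begin{align*}
h(0.097)&=0.45941,& h(0.57)&=0.98582,\\
h(0.167)&=0.65080,& h(0.027)&=0.17912.
\end{align*}
Hence $1+h(p)<1.4595$ and $\Psi(p,\delta)<1.4603$.
\end{IEEEproof}

The first line of the definition of $\Psi$ is the exponent in (\ref{eq:count}). The second line is the price of making these pairs typical.

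\section{An upper bound on the corner capacity}\label{sec:corner}

When $R_1$ is close to $1$, the first codeword is almost uniform. If it is independent of the second codeword, the channel simply reveals a random half of the symbols of the latter. We couple one third of the positions and leave the others independent. The symbols revealed in the independent part are then about as numerous as the coupled ones, so the two sets carry about the same entropy. If this entropy is small, the receiver learns little from the independent part. If it is large, the coupling is effective.

\begin{theorem}\label{thm:corner}
For every $\lambda>0$,
\begin{equation}\label{eq:corner}
3C_0^*\le\log\Gamma_\lambda-1+\max_{0\le s\le1}\{\eta(s)-f_\lambda(s)\}.
\end{equation}
In particular,
\[
C_0^*\le0.394 .
\]
\end{theorem}

\begin{IEEEproof}
Consider uniquely decodable pairs with $n\to\infty$ and $\log|A|=n-o(n)$, and let $m=\lfloor n/3\rfloor$. By (\ref{eq:chain}),
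\begin{equation}\label{eq:defect}
\sum_{j=1}^n\E\big[1-\eta(1-U_j^2)\big]=o(n)
\end{equation}
for any ordering of the positions.

We first choose the positions to be coupled. Let $\bY$ be uniform on $B$, and let $H_k$ be the mean of $H(Y_T)$ over all $k$-subsets $T\subseteq[n]$. Then $|H_k-H_m|\le|k-m|$. Pick a uniformly random $m$-set $J$, and then a uniformly random subset $T$ of $K=[n]\setminus J$. Given its size, $T$ is uniform among the subsets of $[n]$ of that size, and the mean of $\big||T|-m\big|$ is $O(\sqrt n)$. It follows that some choice of $J$ satisfies
\begin{equation}\label{eq:J}
2^{-|K|}\sum_{T\subseteq K}H(Y_T)\le H(Y_J)+O(\sqrt n).
\end{equation}
Permute the positions in both codes so that $J$ consists of the last $m$ of them. By the chain rule, (\ref{eq:eta}), (\ref{eq:defect}) and the concavity of $\eta$,
\begin{equation}\label{eq:HJ}
H(Y_J)=\sum_{j\in J}\E\,\eta(1-V_j^2)\le m\,\eta(\bar s_J)+o(n).
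\end{equation}
Both (\ref{eq:J}) and (\ref{eq:HJ}) remain true when $B$ is replaced by $-B$.

Let the positions in $J$ be $\lambda$-coupled, and take $c=0$ in the positions of $K$. Equation (\ref{eq:partial}) with $j=n-m$ shows that $X_K$ is independent of $\bY$.

To estimate $H(Z_K)$ we compare $X_K$ with a uniform vector $\tilde X_K$, as in \cite{marton}. Generate the two vectors together from left to right, independently of $\bY$. Given the past, let $X_j$ have mean $U_j$, let $\tilde X_j$ be uniform, and let them differ with probability $|U_j|/2$. By Lemma \ref{lem:eta} and (\ref{eq:defect}) we have $\sum_j\E U_j^2=o(n)$, and hence $\sum_j\E|U_j|=o(n)$. The ternary vector $X_K-\tilde X_K$ thus has $o(n)$ nonzero entries on average, so its entropy is $o(n)$. Therefore
\[
H(Z_K)\le H(\tilde X_K+Y_K)+o(n).
\]
Knowing $\tilde X_K+Y_K$ is the same as knowing the set $T$ on which the two vectors agree, together with $Y_T$. This set is a uniform subset of $K$ independent of $\bY$. By (\ref{eq:J}) and (\ref{eq:HJ}),
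\begin{equation}\label{eq:ZK}
H(Z_K)\le n-m+m\,\eta(\bar s_J)+o(n).
\end{equation}
The same bound holds for the pair $(A,-B)$.

Substitute $H(\bZ)\le H(Z_K)+\sum_{j\in J}H(Z_j)$ into (\ref{eq:exact}) and take the mean over the two pairs. From (\ref{eq:ZK}) and Lemma \ref{lem:block} we obtain
\begin{multline*}
\log(|A||B|)\le n-m\\
+m\big(\eta(\bar s_J)+\log\Gamma_\lambda-f_\lambda(\bar s_J)\big)+o(n).
\end{multline*}
Since $\log|A|=n-o(n)$, this proves (\ref{eq:corner}).

For the numerical bound take $\lambda=\frac14\log51$. The function $g=\eta-f_\lambda$ is concave by Lemmas \ref{lem:eta} and \ref{lem:f}, so it lies below its tangent at $s_0=4p(1-p)$, where we take $p=11/35$. The expression maximized in (\ref{eq:f}) is strictly concave in $\delta$. It is stationary at $\delta=2/7$, because
\[
h'(\tfrac1{35})-h'(\tfrac35)=\log34-\log\tfrac23=4\lambda .
\]
Hence
\[
g(s_0)=2h(\tfrac{11}{35})-\tfrac12h(\tfrac35)-\tfrac12h(\tfrac1{35})-\tfrac47\lambda<0.4068 .
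\]
By stationarity, the derivative of (\ref{eq:f}) in $p$ can be computed with $\delta$ held fixed. As $ds/dp=52/35$, we get
\begin{align*}
\tfrac{52}{35}\,g'(s_0)&=2h'(\tfrac{11}{35})-\tfrac12h'(\tfrac35)-\tfrac12h'(\tfrac1{35})\\
&=\tfrac12\log\frac{995328}{995588}.
\end{align*}
Thus $|g'(s_0)|<0.0002$, and $g<0.4070$ on $[0,1]$. Since $\log\Gamma_\lambda<1.7744$, inequality (\ref{eq:corner}) gives $3C_0^*<1.1814$.
\end{IEEEproof}

Together with the constructions of \cite{mo} and \cite{klwy}, Theorems \ref{thm:sum} and \ref{thm:corner} give the following.

\begin{theorem}
\[
1.3178\le C_0\le1.4603,\qquad 0.25\le C_0^*\le0.394 .
\]
\end{theorem}

\section{Conclusion}

We have shown that the zero-error sum capacity of the binary adder channel is smaller than $3/2$. No point of the dominant face of the ordinary capacity region can therefore be approached by uniquely decodable pairs. The reason is that codes of sum rate above one bit contain many atypical pairs of words, which the average error criterion may ignore and the zero-error criterion may not. The same argument improves the bound at the corners of the region and applies to noisy channels under maximal error. The exact values of $C_0$ and $C_0^*$ remain unknown, and we have no reason to think that our bounds on them are tight.

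\appendix

\subsection{Proof of Lemma \ref{lem:eta}}

The Taylor series of $h$ at $1/2$ gives
\[
1-\eta(s)=\frac1{\ln2}\sum_{k\ge1}\frac{(1-s)^k}{2k(2k-1)} .
\]
Every term is nonnegative, decreasing and convex on $[0,1]$. Hence $\eta$ is increasing and concave, and the first term gives the stated lower bound on $1-\eta(s)$. Differentiating the series and multiplying by $s=1-(1-s)$, we find that for $0<s\le1$,
\[
s\,\eta'(s)=\frac1{\ln2}\Big(\frac12-\sum_{k\ge1}\frac{(1-s)^k}{4k^2-1}\Big).
\]
The right side increases with $s$. For fixed $r\in(0,1]$, therefore,
\[
\frac{d}{ds}\big(\eta(s)-\eta(rs)\big)=\frac{s\,\eta'(s)-rs\,\eta'(rs)}s\ge0 .
\]
It follows that $\eta(s)-\eta(rs)\le\eta(1)-\eta(r)$, which is (\ref{eq:eta}). If $rs=0$, then (\ref{eq:eta}) follows from $\eta(0)=0$ and $\eta\le1$.

\subsection{Proof of Lemma \ref{lem:f}}

Let $s=(1-u^2)(1-v^2)$. If $s=0$, only $c=0$ is admissible and $F_\lambda(u,v)=0$. Assume that $s>0$. The admissible values of $c$ form an interval with $0$ in its interior. On this interval $i(u,v,c)$ is strictly convex in $c$, and
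\begin{align*}
\frac{\partial i}{\partial c}
&=\frac14\log\frac{\pi(1,-1)\,\pi(-1,1)}{\pi(1,1)\,\pi(-1,-1)}\\
&=\frac14\log\frac{s+2c(1-uv)+c^2}{s-2c(1+uv)+c^2}.
\end{align*}
This derivative vanishes at $c=0$ and tends to $\pm\infty$ at the ends of the interval. The maximum in (\ref{eq:F}) is therefore attained at the unique point $c(\lambda)>0$ where $\partial i/\partial c=\lambda$. As a function of $\lambda$, the quantity $F_\lambda$ is the Legendre transform of $i$, so $\partial F_\lambda/\partial\lambda=c(\lambda)$ and $F_0=0$.

Put
\[
k(\lambda)=\frac{2^{4\lambda}+1}{2^{4\lambda}-1}>1 .
\]
The equation $\partial i/\partial c=\lambda$ can be rewritten as
\[
c^2-2\big(k(\lambda)+uv\big)c+s=0 .
\]
Since $k(\lambda)\pm uv>1-|uv|\ge\sqrt s$, it has two distinct positive roots, whose product is $s$. By the Cauchy--Schwarz inequality an admissible $c$ satisfies $|c|\le\sqrt s$, so $c(\lambda)$ is the smaller root. With $\varphi(k,s)=k-\sqrt{k^2-s}$, we obtain
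\begin{equation}\label{eq:integral}
F_\lambda(u,v)=\int_0^\lambda\varphi\big(k(t)+uv,\,s\big)\,dt .
\end{equation}
This formula is also valid for $s=0$. In particular,
\[
f_\lambda(s)=\int_0^\lambda\varphi\big(k(t),s\big)\,dt .
\]
For fixed $k>1$, the function $\varphi(k,s)$ is increasing and convex in $s\in[0,1]$, and hence so is $f_\lambda$. For fixed $s$, it is convex in $k$ on $[\sqrt s,\infty)$, so that
\[
\varphi\big(k(t)+uv,s\big)+\varphi\big(k(t)-uv,s\big)\ge2\varphi\big(k(t),s\big).
\]
Integrating over $t$ and using (\ref{eq:integral}) completes the proof.

\begin{thebibliography}{99}

\bibitem{ahl} R.~Ahlswede, ``Multi-way communication channels,'' in \emph{Proc. 2nd Int. Symp. Inf. Theory} (Tsahkadsor, 1971), Budapest, 1973.

\bibitem{abd} N.~P.~Anthapadmanabhan, A.~Barg, and I.~Dumer, ``On the fingerprinting capacity under the marking assumption,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, 2008.

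\bibitem{akkn} P.~Austrin, P.~Kaski, M.~Koivisto, and J.~Nederlof, ``Sharper upper bounds for unbalanced uniquely decodable code pairs,'' \emph{IEEE Trans. Inf. Theory}, vol.~64, 2018.

\bibitem{barrett} J.~Barrett, N.~Linden, S.~Massar, S.~Pironio, S.~Popescu, and D.~Roberts, ``Nonlocal correlations as an information-theoretic resource,'' \emph{Phys. Rev. A}, vol.~71, 2005.

\bibitem{cfm} T.~A.~Courtade, M.~Fathi, and D.~Mikulincer, ``Stochastic proof of the sharp symmetrized Talagrand inequality,'' \emph{C. R. Math.}, vol.~362, 2024.

\bibitem{dueck} G.~Dueck, ``Maximal error capacity regions are smaller than average error capacity regions for multi-user channels,'' \emph{Probl. Control Inf. Theory}, vol.~7, 1978.

\bibitem{kl} T.~Kasami and S.~Lin, ``Coding for a multiple-access channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~22, 1976.

\bibitem{klwy} T.~Kasami, S.~Lin, V.~K.~Wei, and S.~Yamamura, ``Graph theoretic approaches to the code construction for the two-user multiple-access binary adder channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~29, 1983.

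\bibitem{kosut} O.~Kosut, ``A second-order converse bound for the multiple-access channel via wringing dependence,'' arXiv:2007.15664.

\bibitem{liao} H.~Liao, ``Multiple access channels,'' Ph.D. dissertation, University of Hawaii, 1972.

\bibitem{lind} B.~Lindstr\"om, ``Determination of two vectors from the sum,'' \emph{J. Combin. Theory}, vol.~6, 1969.

\bibitem{marton} K.~Marton, ``A simple proof of the blowing-up lemma,'' \emph{IEEE Trans. Inf. Theory}, vol.~32, 1986.

\bibitem{mo} M.~Mattas and P.~R.~J.~\"Osterg{\aa}rd, ``A new bound for the zero-error capacity region of the two-user binary adder channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, 2005.

\bibitem{os} O.~Ordentlich and O.~Shayevitz, ``An upper bound on the sizes of multiset-union-free families,'' \emph{SIAM J. Discrete Math.}, vol.~30, 2016.

\bibitem{vt} H.~C.~A.~van Tilborg, ``An upper bound for codes in a two-access binary erasure channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~24, 1978.

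\bibitem{ul} R.~Urbanke and Q.~Li, ``The zero-error capacity region of the 2-user synchronous BAC is strictly smaller than its Shannon capacity region,'' in \emph{Proc. IEEE Inf. Theory Workshop}, 1998.

\bibitem{weldon} E.~J.~Weldon, Jr., ``Coding for a multiple-access channel,'' \emph{Inform. Control}, vol.~36, 1978.

\bibitem{wiman} M.~Wiman, ``Improved constructions of unbalanced uniquely decodable code pairs,'' Bachelor's thesis, KTH, 2017.

\end{thebibliography}

\end{document}
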